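\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\nrm}[1]{\left\| #1 \right\|}
\newcommand{\scal}[1]{\left\langle #1 \right\rangle}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{rem}{Remark}

\begin{document}

\title{Efficient, recursive and robust estimation of a high dimensional center: the minimax rate under a memory constraint}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The geometric median can be estimated recursively with a memory that is linear in the dimension $d$, but a fraction $\eps$ of outliers can move it by $\eps\sqrt d$. Estimators that keep the whole sample can reduce this bias to $\eps$. We determine what is possible in between. For $n$ Gaussian observations, of which any $\eps n$ may be replaced, we prove that the smallest error of a deterministic recursive estimator with $s$ bits of memory is, up to logarithmic factors,
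\[
\sqrt{\frac dn}+\Big(1+\frac{d^2}{s}\Big)^{1/4}\Big(\eps+\eps^{1/2}\Big(\frac dn\Big)^{1/4}\Big).
\]
The lower bound is unconditional and covers arbitrary update rules. It shows that a dimension free bias requires a quadratic memory, however large the sample is. With a nearly linear memory the optimal bias is $\eps d^{1/4}$, and it is attained by a new algorithm. With the same memory, no estimator keeps the parametric rate under more than about $\sqrt n$ outliers, which is the tolerance of the geometric median.
\end{abstract}

\section{Introduction}

Large samples of curves, or of other high dimensional vectors, are often too big to be stored and too big to be screened for outliers. To locate their center one would like an estimator that is accurate, that is updated recursively from a small state, and that resists contamination. Cardot, C\'enac and Zitt \cite{CCZ} showed that the geometric median can be estimated by an averaged stochastic gradient algorithm, which stores two vectors and has the same limit law as the static estimator. Non asymptotic confidence balls were obtained in \cite{CCG}.

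The robustness of the geometric median deteriorates with the dimension. For standard Gaussian data in $\R^d$, a fraction $\eps$ of outliers can shift it by an amount of order $\eps\sqrt d$. Tukey's median has the optimal error $\sqrt{d/n}+\eps$ \cite{CGR}, and since \cite{DKKLMS,LRV} a nearly dimension free bias is known to be attainable in polynomial time. These procedures store the sample, or at least a $d\times d$ matrix. One may then ask whether a better recursion could be as light as that of \cite{CCZ} and as robust as Tukey's median.

\medskip

There are positive answers when the outliers cannot depend on the run of the algorithm. Diakonikolas, Kane, Pensia and Pittas \cite{DKPP} obtain a dimension free bias with a nearly linear memory, in one pass, when the stream is drawn independently from a contaminated law. With a polylogarithmic number of passes and private random bits, their filter also handles arbitrary replacements. Superlinear memory lower bounds for robust mean testing were recently proved in \cite{PGVSV}. They concern independent contamination too, and they vanish when the sample is large. When each observation is separately compressed or privatized, it is known that manipulation attacks become more harmful \cite{CSU,ASZ}. Without any memory constraint, the sensitivity of accurate estimators to replacements is studied in \cite{IKMS}.

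We consider here the classical finite sample notion of robustness \cite{DH}: the estimator is a fixed function of the data, and it is judged on the worst replacement of $\eps n$ observations. This is also called strong contamination. As far as we know, the effect of a memory constraint in this model had not been determined. We find it, up to logarithmic factors, jointly in the sample size, the dimension, the memory and the contamination level.

\medskip

The result rests on three arguments. The first shows that an adversary can make the law of the successive memory states exactly independent of the center. It combines reverse hypercontractivity \cite{Bor} with Marton's coupling \cite{Mar}. For earlier uses of the former in converse theorems, and of concentration of measure in poisoning attacks, see \cite{LHV} and \cite{MDM}. The second argument deals with smaller numbers of outliers. Each block of data is turned into an exact Gaussian sample around a decoy center, which is produced by a Gibbs sampler for the current posterior law. Translating a random subset of the sample is a device also found in \cite{IKMS}. The third argument is an algorithm. It looks at a few linear forms of the data at a time, estimates them by the dimension halving method of Lai, Rao and Vempala \cite{LRV}, and recovers the center by $\ell_1$ decoding, as in \cite{CT}, in a Kashin frame \cite{Kas}.

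\medskip

Section~\ref{sec:def} introduces the model and the algorithm. The lower and upper bounds are stated in Section~\ref{sec:res}, and Section~\ref{sec:ill} describes the three regimes they reveal. After some concluding remarks, Section~\ref{sec:proofs} contains all the proofs.

\section{The model and the algorithm}\label{sec:def}

\subsection{Definitions and assumptions}

We write $\nrm{\cdot}$ for the Euclidean norm and for the operator norm. The letters $c$ and $C$ denote positive universal constants that may change from line to line. We work under the following assumptions.
\begin{itemize}
\item[\bf A1.] The clean sample $X=(X_1,\dots,X_n)$ consists of independent $\cN(m,I_d)$ vectors, with $\nrm m\le M$ for a known $M\ge\sqrt d$.
\item[\bf A2.] The estimator reads a sequence $x$ in the set $\cC_\eps(X)$ of sequences that differ from $X$ in at most $\eps n$ positions, where $0<\eps\le1/2$.
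\end{itemize}
The center $m$ is both the mean and the geometric median of the clean law.

A \emph{recursive estimator with $s$ bits} starts from a fixed state $S_0$ and computes
\[
S_t=F_t(S_{t-1},x_t)\in\{0,1\}^s,\qquad \widehat m(x)=G(S_n)\in\R^d .
\]
The Borel maps $F_t$ and $G$ are arbitrary and may depend on $n,d,\eps$ and $M$. Only the state carried from one observation to the next is counted. A $p$-pass estimator reads the same sequence $p$ times in this way. We always suppose that $s\ge d$.

The error under contamination is
\[
\Err=\sup_{x\in\cC_\eps(X)}\nrm{\widehat m(x)-m}.
\]
Let $R_p$ be the infimum of the $r$ such that some $p$-pass estimator with $s$ bits satisfies $\PP_m[\Err>r]\le1/4$ whenever $\nrm m\le M$. We put
\[
\kappa=1+\frac{d^2}{s},\qquad \ell=\ln(3ndM),\qquad
\rho=\sqrt{\frac dn}+\kappa^{1/4}\Big(\eps+\eps^{1/2}\Big(\frac dn\Big)^{1/4}\Big).
\]

\subsection{Two robustness benchmarks}

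Whatever the memory, one has the classical bound
\begin{equation}\label{eq:classical}
R_p\ge c\big(\sqrt{d/n}+\eps\big),
\end{equation}
whose short proof is recalled in Section~\ref{sec:tools}. Thus $\sqrt{nd}$ is the largest order of the number of outliers that is compatible with the parametric rate $\sqrt{d/n}$.

For the geometric median and $d\ge2$, the Hessian at $m$ of $u\mapsto\E\nrm{X_1-u}$ is $(1-1/d)\,\E[\nrm{X_1-m}^{-1}]\,I_d$. Its gross error sensitivity, the norm of the inverse of this operator (see \cite{CCZ}), is of order $\sqrt d$. The resulting bias $\eps\sqrt d$ stays below $\sqrt{d/n}$ for up to $\sqrt n$ outliers.

\subsection{The algorithm}\label{sec:algo}

If $\eps n<1$ there is no outlier, and we take the mean of the rounded observations. Suppose that $\eps n\ge1$. By adding zero coordinates we may assume that $d$ is a power of $4$. The covariance is then a known matrix bounded by $I_d$.

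\paragraph{A redundant system of coordinates.}
By Kashin's theorem \cite{Kas} there is a universal $a>0$ such that, for each $q$, some orthogonal $q\times q$ matrix $U$ satisfies
\begin{equation}\label{eq:kashin}
\nrm v_1+\nrm{Uv}_1\ge\sqrt{aq}\,\nrm v,\qquad v\in\R^q .
\end{equation}
Fix such a matrix for $q=\sqrt d$; it has only $d$ entries. Following \cite{IS}, let $A$ be the $4d\times d$ matrix obtained by stacking the orthogonal matrices $I\otimes I$, $I\otimes U$, $U\otimes I$ and $U\otimes U$.

Let $w$ be the largest power of $2$ not exceeding $s/(C_1\ell^2)$, where $C_1$ is a large constant. Let $b$ be the largest power of $2$ not exceeding
\begin{equation}\label{eq:b}
\max\Big\{1,\ \min\big(\eps\sqrt{wn/d},\ \sqrt w,\ d,\ \eps^2n\big)\Big\}.
\end{equation}
Cut $A$ into $4d/b$ groups $A_g$ of $b$ consecutive rows. Cut the stream into $K=\max(1,4db/w)$ consecutive slots of length $N=\lfloor n/K\rfloor$, and share the groups equally among the slots. During a slot, for each group $g$ assigned to it, we estimate $A_gm$ from the vectors $y_t=A_gx_t\in\R^b$, as described below. These estimates are put together in a vector $\widehat y\in\R^{4d}$. The output is the point of least norm in
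\begin{equation}\label{eq:decode}
\arg\min_{u\in\R^d}\nrm{Au-\widehat y}_1 .
\end{equation}

\paragraph{The halving procedure.}
Consider one group. The clean $y_t$ have a known covariance $\Sigma\preceq I_b$. Let $\tau=C_2\ell$ with $C_2$ a large constant, let $q_0$ be the smallest power of $2$ that is at least $\max(b,M^2)$, and let $J_0=1+\log_2q_0$. Start from $\theta=0$ and $E=\R^b$. Perform $J_0$ rounds, for $q=q_0,q_0/2,\dots,1$, each on an interval of observations. With $P$ the orthogonal projection on $E$, a round consists of three steps.
\begin{enumerate}
\item Accept $y_t$ if $\nrm{P(y_t-\theta)}^2\le4\tau q$. Put $z_t=P(y_t-\theta)$ if $y_t$ is accepted and $z_t=0$ otherwise.
\item Compute the empirical mean $\bar z$ and covariance $\widehat\Gamma$ of the $z_t$. Replace $\theta$ by $\theta+\bar z$.
\item If $\dim E>q/2$, replace $E$ by the span of the $\lfloor q/2\rfloor$ top eigenvectors of $\widehat\Gamma-P\Sigma P$, seen as an operator on $E$.
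\end{enumerate}
The procedure returns the last value of $\theta$.

\paragraph{Estimation within a slot.}
Put $\beta=(a/16)^2$ and $\eta=2\eps/\beta$. If
\begin{equation}\label{eq:mode}
2J_0\eta+\sqrt{2J_0b/N}\le1/8,
\end{equation}
run the halving procedure once, each round using the next $\lfloor N/J_0\rfloor$ observations. Otherwise, cut the slot into windows of $256b$ observations. Store each window in turn and run all the rounds on it. Return an approximate coordinatewise median of the results: in each coordinate, at least a quarter of the results are at most the returned value, and at least a quarter are at least this value.

Throughout, leftover observations are ignored. The coordinates of the $y_t$ and of the stored estimates are truncated at $\pm e^{C\ell}$ and rounded to multiples of $e^{-C\ell}$.

\section{Minimax results}\label{sec:res}

\subsection{Lower bounds}

The first theorem gives a bias that no amount of data can remove.

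\begin{thm}\label{thm:bias}
Assume (A1) and (A2). For every sample size $n$ and every number of passes $p$,
\[
R_p\ge c\,\eps\Big(1+\frac{d^2}{ps}\Big)^{1/4}.
\]
\end{thm}

In particular, an error of at most $\Lambda\eps$ requires $ps\ge c\,d^2/\Lambda^4$. So no deterministic algorithm can match the multi-pass filter of \cite{DKPP}.

The second theorem shows that sampling error and bias interact. It is the relevant one when there are fewer than $\sqrt{nd}$ outliers.

\begin{thm}\label{thm:cross}
Assume (A1) and (A2). Then
\[
R_1\ge\frac{c}{\sqrt{\ln(2n)}}\ \kappa^{1/4}\eps^{1/2}\Big(\frac dn\Big)^{1/4}.
\]
\end{thm}

\begin{rem}
The proofs bound the failure probability under priors that do not depend on the estimator. Both theorems therefore extend to randomized estimators whose random bits are known to the adversary. They also apply to a Gaussian variable with unrestricted center in a separable Hilbert space, with covariance eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$. Indeed, for any $d\le s$, take $m$ in the span of the first $d$ eigenvectors and treat the other coordinates as known random bits. The bounds then hold after multiplication by $\sqrt{\lambda_d}$.
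\end{rem}

\subsection{Optimality of the algorithm}

\begin{thm}\label{thm:upper}
There are universal constants $\eps_0>0$ and $C$ with the following property. Assume (A1), (A2), $\eps\le\eps_0$ and $s\ge Cd\ell^2$. Then the algorithm of Section~\ref{sec:algo} is a recursive estimator with $s$ bits, and
\[
\PP_m\big[\Err>C\ell^{5/2}\rho\big]\le e^{-2\ell}\qquad\text{whenever }\nrm m\le M .
\]
\end{thm}

With \eqref{eq:classical}, the three theorems give the main result of the paper.

\begin{cor}\label{cor:main}
Under the hypotheses of Theorem~\ref{thm:upper},
\[
\frac{c}{\sqrt{\ln(2n)}}\,\rho\ \le\ R_1\ \le\ C\ell^{5/2}\rho .
\]
\end{cor}

\section{Illustration: the three regimes}\label{sec:ill}

Table~\ref{tab} spells out Corollary~\ref{cor:main} for $s\le d^2$. Logarithmic factors are omitted in this section. The last column gives the order of $1/K$, the proportion of the coordinates of each observation that the algorithm uses.

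\begin{table}[ht]
\centering
\renewcommand{\arraystretch}{1.4}
\begin{tabular}{|c|c|c|}\hline
Number of outliers & Minimax error & Proportion used\\ \hline
$\eps n\le\sqrt{ns/d}$ & $\sqrt{d/n}$ & $1$\\
$\sqrt{ns/d}\le\eps n\le\sqrt{nd}$ & $\eps^{1/2}d^{3/4}(ns)^{-1/4}$ & $\sqrt{ns/d}\,/(\eps n)$\\
$\sqrt{nd}\le\eps n$ & $\eps\,d^{1/2}s^{-1/4}$ & $\sqrt s/d$\\ \hline
\end{tabular}
\caption{Optimal error of recursive estimators with $s$ bits.}\label{tab}
\end{table}

The parametric rate survives up to $\sqrt{ns/d}$ outliers and no further. This number goes from $\sqrt n$ for a linear memory to $\sqrt{nd}$ for a quadratic one, which are the two benchmarks of Section~\ref{sec:def}. In this sense the tolerance of the geometric median cannot be improved by any recursion that stores a few vectors.

Beyond $\sqrt n$ outliers the geometric median is no longer the right target. With a linear memory, the algorithm lowers the bias from $\eps\sqrt d$ to $\eps d^{1/4}$ as soon as $n\ge d/\eps^2$. It does so by discarding most of each observation. Theorem~\ref{thm:cross} shows that the resulting loss of accuracy cannot be avoided.

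\section{Concluding remarks}

On clean data, recursive estimation of the center costs nothing at first order. Under replacement contamination it has a cost that is polynomial in the dimension, and this cost is governed by the single ratio $d^2/s$.

Several questions remain. The logarithmic factors and the constant $\eps_0$ have not been optimized, and the algorithm has not been tested numerically. It uses the values of $\eps$ and of the covariance, so adaptive versions would be useful for functional data. Finally, the proof of Theorem~\ref{thm:cross} is sequential, and the minimax rate with several passes is not determined here.

\section{Proofs}\label{sec:proofs}

\subsection{Two tools for the lower bounds}\label{sec:tools}

Relative entropy $\KL$ and mutual information $I$ are measured in nats.

\begin{lem}\label{lem:fano}
Fix an estimator. Let $m\sim\cN(0,\sigma^2I_d)$ with $\sigma\le1/4$, and let $X$ be a clean sample given $m$. Suppose that a random sequence $\tilde x$, defined on the same space, satisfies
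\[
\PP[\tilde x\notin\cC_\eps(X)]\le1/4,\qquad I(m;\widehat m(\tilde x))\le d .
\]
Then, with probability greater than $1/2$, we have $\nrm m\le\sqrt d$ and $\Err>e^{-11}\sigma\sqrt d$.
\end{lem}

\begin{proof}
A ball of radius $r$ has volume at most $(2\pi e r^2/d)^{d/2}$. For $r=e^{-11}\sigma\sqrt d$, its prior mass is thus at most $e^{-10d}$. Fano's inequality gives
\[
\PP[\nrm{\widehat m(\tilde x)-m}\le r]\le\frac{d+\ln2}{10d}<0.17 .
\]
Moreover $\PP[\nrm m>\sqrt d]\le1/16$, and $1/4+1/16+0.17<1/2$.
\end{proof}

Taking $\tilde x=X$ and $\sigma^2=1/(16n)$ gives the term $\sqrt{d/n}$ in \eqref{eq:classical}. For the term $\eps$, take the centers $0$ and $m_1$ with $\nrm{m_1}=\eps/10$. The two laws are at total variation distance at most $\eps/20$. The two samples can then be coupled so that they differ in at most $\eps n$ positions with probability at least $0.95$. On this event one of the two errors is at least $\eps/20$.

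\medskip

The second tool says that a short summary of a block carries little information on a random contrast. Let $1\le k<B$. For a block $g=(g_1,\dots,g_B)\in(\R^d)^B$ with mean $\bar g$, and a set $T$ of $k$ indices, put
\[
D_T(g)=\frac1{B-k}\sum_{i\notin T}g_i-\bar g,\qquad V=\frac1{B-k}-\frac1B=\frac{k}{B(B-k)}.
\]
We call \emph{residuals} the $g_i$ centered by their mean within $T$ or within $T^c$, according to the set containing $i$. A block is determined by $\bar g$, $D_T(g)$ and the residuals.

Let $Q$ be the law of $(\zeta+G_i)_{i\le B}$, where the $G_i$ are independent $\cN(0,I_d)$ vectors and $\zeta$ is independent of them. Under $Q$ these three components are independent, and $D_T\sim\cN(0,VI_d)$.

\begin{lem}\label{lem:contrast}
Let $\nu$ be a law on blocks and let $\nu_T$ be the law of $D_T$ under $\nu$. If $T$ is uniform among the sets of size $k$, then
\[
\E_T\,\KL\big(\nu_T\,\|\,\cN(0,VI_d)\big)\le\frac{\KL(\nu\|Q)}{B-1}.
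\]
\end{lem}

\begin{proof}
This is a case of the entropic Brascamp--Lieb inequality, and we recall the semigroup argument (see \cite{CC}). The contrast depends only on the centered block. Under $Q$, the latter has the standard Gaussian law $\gamma$ on the space $L=\{g:\sum_i g_i=0\}$. By data processing, it suffices to consider a law $f\gamma$ on $L$ with finite relative entropy.

Up to an isometry, $D_T/\sqrt V$ is the orthogonal projection $P_T=(z_Tz_T^\top)\otimes I_d$, where $z_T\in\R^B$ is a unit vector whose coordinates sum to zero. By permutation invariance, $\E_TP_T=\mathrm{Id}_L/(B-1)$. Let $f_t$ be the evolution of $f$ under the Ornstein--Uhlenbeck semigroup. De Bruijn's identity reads
\[
\KL(f\gamma\|\gamma)=\int_0^\infty\!\!\int\frac{\nrm{\nabla f_t}^2}{f_t}\,d\gamma\,dt .
\]
The semigroup commutes with taking marginals. By the Cauchy--Schwarz inequality, the relative entropy of the marginal on the range of $P_T$ is thus bounded by the same integral with $P_T\nabla f_t$ in place of $\nabla f_t$. It remains to average over $T$.
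\end{proof}

\subsection{Proof of Theorem~\ref{thm:bias}}

By \eqref{eq:classical}, it suffices to prove that $R_p^2\ge c\,\eps^2d/\sqrt{ps}$. Put $B=\lceil8\sqrt{ps}/\eps\rceil\ge16$. If $B>\eps n/4$, then $\eps^2d/\sqrt{ps}\le36d/n$ and \eqref{eq:classical} concludes. Assume therefore that $B\le\eps n/4$, and set
\[
k=\lfloor\eps B/4\rfloor\ge\eps B/8,\qquad K=\lfloor n/B\rfloor,\qquad \sigma^2=V/2 .
\]
Then $\sigma\le1/4$ and $\sigma^2\ge c\,\eps^2/\sqrt{ps}$. Let $m\sim\cN(0,\sigma^2I_d)$. We construct a sequence $\tilde x$ to which Lemma~\ref{lem:fano} applies. It consists of $K$ blocks of length $B$, followed by zeros.

\paragraph{Step 1 --- one block.}
Take $\zeta\sim\cN(0,\sigma^2I_d)$ in the definition of $Q$. Let $P_{m,T}$ be the law obtained from $Q$ by changing the law of $D_T$ to $\cN(m,\sigma^2I_d)$, while leaving the two other independent components unchanged. Under $P_{m,T}$, the mean over $T^c$ is $\bar g+D_T$. It is Gaussian, with expectation $m$ and covariance $(1/B+2\sigma^2)I_d=I_d/(B-k)$. Hence \emph{the rows outside $T$ are independent $\cN(m,I_d)$ vectors}.

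We claim that every set $\mathcal A$ of blocks with $Q(\mathcal A)>0$ satisfies
\begin{equation}\label{eq:cell}
\E_{m,T}\ln\frac{Q(\mathcal A)}{P_{m,T}(\mathcal A)}\le\frac1{B-1}\ln\frac1{Q(\mathcal A)} .
\end{equation}
Let $f$ be the density of $D_T/\sqrt V$ under $Q(\cdot\,|\,\mathcal A)$, with respect to $\gamma=\cN(0,I_d)$. The vector $u=m/\sigma$ has law $\gamma$, and
\[
\frac{P_{m,T}(\mathcal A)}{Q(\mathcal A)}=\mathcal Uf(u),\qquad\text{where}\quad \mathcal Uf(u)=\int f\Big(\frac{u+z}{\sqrt2}\Big)\,d\gamma(z).
\]
Borell's reverse hypercontractive inequality \cite{Bor}, for the exponents $0$ and $1/2$ and the correlation $1/\sqrt2$, is the first of the two inequalities
\[
\int\ln\mathcal Uf\,d\gamma\ \ge\ 2\ln\int\sqrt f\,d\gamma\ \ge\ -\int f\ln f\,d\gamma .
\]
The second one is Jensen's inequality for the measure $f\gamma$. Averaging over $T$ and applying Lemma~\ref{lem:contrast} to $\nu=Q(\cdot\,|\,\mathcal A)$ proves \eqref{eq:cell}.

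\paragraph{Step 2 --- the transcript.}
Let $\omega$ be the list of the $pK$ states reached at the ends of the blocks, over all passes. It determines the output. The inputs with transcript $\omega$ form a product set $\mathcal A_1(\omega)\times\dots\times\mathcal A_K(\omega)$, since the only constraint on a block is that, in each pass, it carries the prescribed initial state to the prescribed final state.

Draw independent uniform sets $T_1,\dots,T_K$, independently of $m$. Put $\mathbf P=\bigotimes_jP_{m,T_j}$ and $\mathbf Q=Q^{\otimes K}$, which are equivalent measures. Given $m$ and the $T_j$, draw the blocks of $\tilde x$ from
\[
\widetilde{\mathbf P}=\sum_\omega\mathbf Q(\omega)\,\mathbf P(\cdot\,|\,\omega).
\]
The law of the transcript of $\tilde x$ does not depend on $m$, so $I(m;\widehat m(\tilde x))=0$. Applying \eqref{eq:cell} to each factor $\mathcal A_j(\omega)$ yields
\[
\E\,\KL(\widetilde{\mathbf P}\|\mathbf P)
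=\sum_\omega\mathbf Q(\omega)\,\E\ln\frac{\mathbf Q(\omega)}{\mathbf P(\omega)}
\le\frac1{B-1}\sum_\omega\mathbf Q(\omega)\ln\frac1{\mathbf Q(\omega)}
\le\frac{pKs\ln2}{B-1}\le\frac{psn}{B^2}.
\]

\paragraph{Step 3 --- coupling with a clean sample.}
Marton's inequality \cite{Mar} states that a law $\nu$ can be coupled with a product law $\mu$ on at most $n$ coordinates in such a way that the expected number of differing coordinates is at most $\sqrt{n\KL(\nu\|\mu)/2}$. Given $m$ and the $T_j$, apply it to the marginals of $\widetilde{\mathbf P}$ and $\mathbf P$ on the rows outside the sets $T_j$. By Step~1, the second marginal is a clean sample. Complete it with independent $\cN(m,I_d)$ vectors to obtain $X$.

By Step~2 and Jensen's inequality, the expected number of disagreements on the coupled rows is at most $n\sqrt{ps}/B\le\eps n/8$. It exceeds $\eps n/2$ with probability at most $1/4$. There are at most $kK+B\le\eps n/2$ other positions. Hence $\PP[\tilde x\notin\cC_\eps(X)]\le1/4$, and Lemma~\ref{lem:fano} gives $R_p\ge e^{-11}\sigma\sqrt d$. \qed

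\subsection{Proof of Theorem~\ref{thm:cross}}

We first construct the decoy center. In the next lemma, $H$ stands for the information already disclosed on $m$.

\begin{lem}\label{lem:decoy}
Let $v>0$, let $J\ge1$ be an integer, and let $(m,H)$ be a pair of random vectors with $m\sim\cN(0,\frac v3I_d)$. One can adjoin random vectors $m',D,D'$ such that:
\begin{enumerate}
\item[(i)] $m+D=m'+D'$;
\item[(ii)] $D$ and $D'$ have law $\cN(0,JvI_d)$, $D$ is independent of $(m,H)$, and $D'$ is independent of $(m',H)$;
\item[(iii)] if $Y=m+\sqrt v\,Z$, with $Z$ standard Gaussian and independent of all the rest, then
\[
I(m;m'\,|\,H)\le d/6\qquad\text{and}\qquad I(m;m'\,|\,H)-2I(Y;m'\,|\,H)\le2^{-J}d/3 .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Given $H$, run the following Gibbs sampler. Draw $m_0$ from the conditional law of $m$. For $i\ge1$, put $Y_i=m_{i-1}+\sqrt v\,Z_i$ with a fresh standard Gaussian vector $Z_i$, and draw $m_i$ from the conditional law of $m_{i-1}$ given $(Y_i,H)$. Given $H$, this chain is stationary and reversible.

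Put $a_i=I(m_0;m_i\,|\,H)$. For $i\ge1$, data processing gives
\[
a_i\le I(m_0;Y_1\,|\,H)\le I(m_0;Y_1)=\tfrac d2\ln\tfrac43\le d/6 .
\]
Either $a_j\le2a_{j+1}$ for some $1\le j<J$, or $a_J\le2^{1-J}a_1$. In both cases there is $j\in\{1,\dots,J\}$ with $a_j-2a_{j+1}\le2^{-J}d/3$.

The pair $(m_j,H)$ has the law of $(m,H)$, so we may identify $m$ with $m_j$. Put $m'=m_0$ and
\[
D'=\sum_{i=1}^j(Y_i-m_{i-1})+W,\qquad D=\sum_{i=1}^j(Y_i-m_i)+W,
\]
where $W\sim\cN(0,(J-j)vI_d)$ is independent of the rest. Then (i) holds. The assertion on $D'$ in (ii) is clear, and the one on $D$ follows by reversing the chain. Finally, $(m',Y,H)$ has the law of $(m_0,Y_{j+1},H)$. Thus $I(Y;m'\,|\,H)\ge a_{j+1}$, which proves (iii).
\end{proof}

We turn to the theorem. By \eqref{eq:classical}, it suffices to prove that
\[
R_1^2\ge\frac{c\,\eps\,d^{3/2}}{\sqrt{ns}\,\ln(2n)} .
\]
Put $B=\lceil2\sqrt{ns/d}\,\rceil$. If $B>\eps n/2$, then $\eps d^{3/2}/\sqrt{ns}\le6d/n$ and \eqref{eq:classical} concludes. Assume that $B\le\eps n/2$. Then $\eps B\ge2B^2/n\ge8$, and $B\ge16$. Set
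\[
k=\lfloor\eps B/2\rfloor,\quad K=\lfloor n/B\rfloor,\quad J=\lceil\log_2(2n)\rceil,\quad v=V/J,\quad\sigma^2=v/3 .
\]
Since $\eps/(4B)\le V\le1/B$, we have $\sigma\le1/4$, and $\sigma^2d$ has the required order. Let $m\sim\cN(0,\sigma^2I_d)$. Again we construct a sequence $\tilde x$, made of $K$ blocks followed by zeros, to which Lemma~\ref{lem:fano} applies.

\paragraph{Step 1 --- the contaminated blocks.}
Let $H_j$ be the list of the decoys of the first $j$ blocks and of the states reached at the ends of these blocks; $H_0$ is empty. To build block $j$, apply Lemma~\ref{lem:decoy} with $H=H_{j-1}$, drawing $(m',D,D')$ independently of the past given $(m,H)$. Independently of everything, draw a uniform set $T$ of size $k$ and a standard Gaussian block $G$.

Let $g$ be the block with mean $m'+\bar G$, with contrast $D_T(g)=D'$, and with the same residuals as $G$. It is the $j$-th block of $\tilde x$. Let $S$ be the state after reading it, and put $H_j=(H,m',S)$. Since $Jv=V$, this block has two properties.
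\begin{enumerate}
\item[(a)] Given $(m',H,T)$, all the rows of $g$ are independent $\cN(m',I_d)$ vectors, by (ii). In particular, $T$ is independent of $(g,m',H)$.
\item[(b)] Given $m$, $T$ and the past, the rows outside $T$ are independent $\cN(m,I_d)$ vectors. Indeed, by (i) their mean is $m+D+\bar G$. By (ii) it has conditional law $\cN(m,I_d/(B-k))$, and it is independent of the residuals.
\end{enumerate}
Replace the rows in the sets $T$, and the final zeros, by fresh $\cN(m,I_d)$ vectors. By (b), this gives a clean sample $X$. As $kK+B\le\eps n$, we always have $\tilde x\in\cC_\eps(X)$.

\paragraph{Step 2 --- what the state learns from one block.}
The set $T$ is independent of $(m,m',H)$. Given $(m',H,T,D')$, the state $S$ is independent of $m$. Therefore
\begin{equation}\label{eq:leak}
I(m;S\,|\,m',H)\le I(D';S\,|\,m',H,T)\le\frac{I(g;S\,|\,m',H)}{B-1}\le\frac{s\ln2}{B-1}\le\frac sB .
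\end{equation}
The second inequality is Lemma~\ref{lem:contrast}, with $\zeta=m'$ and with $\nu$ the law of $g$ given $(S,m',H)$. By (a), further conditioning on $T$ does not change this law.

\paragraph{Step 3 --- a potential.}
Let $Y=m+\sqrt v\,Z$, with $Z$ standard Gaussian and independent of the whole construction. Put
\[
\Phi_j=I(m;H_j)-2I(Y;H_j).
\]
The chain rule, property (iii) and \eqref{eq:leak} give
\[
\Phi_j-\Phi_{j-1}\le I(m;m'\,|\,H)-2I(Y;m'\,|\,H)+I(m;S\,|\,m',H)\le\frac d{6n}+\frac sB ,
\]
all terms being finite. Since $\Phi_0=0$, we get $\Phi_K\le d/6+ns/B^2\le d/2$.

On the other hand, after normalization, $Y$ is obtained from the Gaussian vector $m$ by an Ornstein--Uhlenbeck kernel with squared correlation $\sigma^2/(\sigma^2+v)=1/4$. By the logarithmic Sobolev inequality \cite{Gro}, this kernel multiplies the relative entropy with respect to the Gaussian measure by at most $1/4$. Applying this to the law of $m$ given $H_K$, we obtain $I(Y;H_K)\le I(m;H_K)/4$. Hence
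\[
I(m;H_K)\le2\Phi_K\le d .
\]
The output $\widehat m(\tilde x)$ is a function of $H_K$, so Lemma~\ref{lem:fano} concludes the proof. \qed

\subsection{Proof of Theorem~\ref{thm:upper}}

The case $\eps n<1$ follows from Gaussian concentration, so we assume that $\eps n\ge1$. The notation is that of Section~\ref{sec:algo}. The hypothesis on $s$ ensures that $w\ge d$. Each slot handles $\min(4d/b,w/b^2)$ groups, which is a positive integer. If $b\ge2$, then \eqref{eq:b} gives $bK/n\le b/n+4db^2/(wn)\le5\eps^2$. If $b=1$, then $bK/n\le4/n\le4\eps$. For $\eps_0$ small enough, we thus have
\[
N\ge\frac n{2K}\ge256b,\qquad\eta\le\frac1{256},\qquad J_0\le C\ell .
\]

\paragraph{Step 1 --- regularity of the clean data.}
Fix a group and put $\mu=A_gm$. The rows of $A_g$ are orthonormal, so $\nrm\mu\le M$. Let $\xi_t=A_gX_t-\mu$. For a fixed set $T$ of indices and $u\ge1$, the standard bounds for Gaussian vectors and matrices \cite[Chapter~4]{Ver} state that, with probability at least $1-4e^{-u}$,
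\[
\Big\|\sum_{t\in T}\xi_t\Big\|\le C\sqrt{|T|(b+u)},\qquad
\Big\|\sum_{t\in T}(\xi_t\xi_t^\top-\Sigma)\Big\|\le C\big(\sqrt{|T|(b+u)}+b+u\big).
\]
There are at most $4d$ groups, $n^2$ intervals, and $n^i$ sets of size $i$. By a union bound, with probability at least $1-e^{-2\ell}$, the following holds for all groups, all intervals $\mathcal I$ with $|\mathcal I|\ge b$, and all sets $T$:
\begin{gather}
\Big\|\sum_{t\in\mathcal I}\xi_t\Big\|\le\sqrt{\tau b|\mathcal I|},\qquad
\Big\|\sum_{t\in\mathcal I}(\xi_t\xi_t^\top-\Sigma)\Big\|\le\tau\sqrt{b|\mathcal I|},\label{eq:reg1}\\
\Big\|\sum_{t\in T}\xi_t\xi_t^\top\Big\|\le\frac\tau2(|T|+b).\label{eq:reg2}
\end{gather}
On this event no clean vector is truncated, and rounding moves each of them by at most $1/(bn)$. With $C_2$ large enough, we may therefore include the rounding errors in the $\xi_t$. The rest of the proof is deterministic, and it applies to every $x\in\cC_\eps(X)$.

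\paragraph{Step 2 --- the halving procedure.}
Suppose that every round uses an interval, of length $L$ say, for which
\begin{equation}\label{eq:alpha}
\frac{\text{number of replaced points}}L+\sqrt{\frac bL}\ \le\ \alpha\ \le\ \frac18 .
\end{equation}
We show that the returned vector satisfies $\nrm{\theta-\mu}\le C\ell\alpha$. The induction hypothesis is that, at the start of round $q$,
\begin{equation}\label{eq:inv}
\dim E\le q,\qquad\nrm{P(\theta-\mu)}^2\le\tau q .
\end{equation}
It holds for $q=q_0$.

Let $T'$ be the set of indices in the interval such that $\nrm{P\xi_t}^2>\tau q$. Taking the trace on $E$ in \eqref{eq:reg2} gives $\tau q|T'|\le\tau q(|T'|+b)/2$, so $|T'|\le b$. Let $T$ consist of $T'$ and of the replaced indices in the interval. Then $|T|\le\alpha L$. By \eqref{eq:reg2} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:removed}
\Big\|\sum_{t\in T}\xi_t\xi_t^\top\Big\|\le\tau\alpha L,\qquad\Big\|\sum_{t\in T}\xi_t\Big\|\le\sqrt\tau\,\alpha L .
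\end{equation}

Put $e_t=z_t-P(\mu-\theta)$, so that $\nrm{e_t}\le3\sqrt{\tau q}$. The mean $\bar e$ is the projection on $E$ of the error after the update. Every point outside $T$ is accepted, and for such a point $e_t=P\xi_t$. Define
\[
f=\frac1L\sum_{t\in T}e_t,\qquad W=\frac1L\sum_{t\in T}e_te_t^\top .
\]
We have $ff^\top\preceq\alpha W$, $\nrm f\le3\alpha\sqrt{\tau q}$ and $\tr W\le9\alpha\tau q$. From \eqref{eq:reg1} and \eqref{eq:removed},
\[
\nrm{\bar e-f}\le2\sqrt\tau\,\alpha,\qquad\Big\|\frac1L\sum_{t\notin T}e_te_t^\top-P\Sigma P\Big\|\le2\tau\alpha .
\]
In particular $\nrm{\bar e}\le5\alpha\sqrt{\tau q}\le\sqrt{\tau q/2}$, which gives \eqref{eq:inv} for the next round.

Now $\widehat\Gamma=L^{-1}\sum_te_te_t^\top-\bar e\bar e^\top$ and $\bar e\bar e^\top\preceq2\alpha W+8\tau\alpha^2I$. Hence, on $E$,
\[
\tfrac12W-3\tau\alpha I\ \preceq\ \widehat\Gamma-P\Sigma P\ \preceq\ W+2\tau\alpha I .
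\]
If $\dim E>q/2$, the $(\lfloor q/2\rfloor+1)$-th largest eigenvalue of $W$ is at most $18\tau\alpha$, by the bound on its trace. The corresponding eigenvalue of $\widehat\Gamma-P\Sigma P$ is then at most $20\tau\alpha$. So every unit vector $h\in E$ orthogonal to the new subspace satisfies $\scal{h,Wh}\le46\tau\alpha$, and
\[
|\scal{h,\bar e}|\le\sqrt{\alpha\scal{h,Wh}}+2\sqrt\tau\,\alpha\le9\sqrt\tau\,\alpha .
\]
Later rounds do not modify $\theta$ in these directions. After the last round $E=\{0\}$, so the discarded subspaces form an orthogonal decomposition of $\R^b$. We conclude that $\nrm{\theta-\mu}\le9\sqrt{J_0\tau}\,\alpha\le C\ell\alpha$.

\paragraph{Step 3 --- one slot.}
Call a slot \emph{good} if it contains at most $\eta N$ replaced points. We claim that each group of a good slot is estimated with an error of at most
\begin{equation}\label{eq:slot}
C\ell^2\big(\eta+\sqrt{b/N}\big).
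\end{equation}
If \eqref{eq:mode} holds, this follows from Step~2 with $\alpha$ equal to the left-hand side of \eqref{eq:mode}.

Otherwise $\eta+\sqrt{b/N}\ge c/\ell$, and it suffices to bound the error by $C\ell$. There are $N'\ge N/(2L)$ windows of length $L=256b$. At most $16\eta N/L\le N'/8$ of them contain more than $L/16$ replaced points. The others satisfy \eqref{eq:alpha} with $\alpha=1/8$, so their results are within $C\ell$ of $\mu$. In each coordinate, at least $N'/8$ of these accurate results are as far from $\mu$ as the approximate median is. Summing the squares over the coordinates shows that the squared error of the median is at most $8(C\ell)^2$. This proves \eqref{eq:slot}.

\paragraph{Step 4 --- decoding.}
We first check, as in \cite{IS}, that
\begin{equation}\label{eq:l1}
\nrm{Ah}_1\ge a\sqrt d\,\nrm h,\qquad h\in\R^d .
\end{equation}
Let $q=\sqrt d$, let $A_0$ be the matrix obtained by stacking $I$ and $U$, and view $h$ as a $q\times q$ matrix. The entries of $Ah$ are those of $A_0hA_0^\top$. Apply \eqref{eq:kashin} to the rows of $A_0h$, then Minkowski's inequality, then \eqref{eq:kashin} to the columns of $h$:
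\[
\nrm{Ah}_1\ge\sqrt{aq}\sum_i\Big(\sum_j(A_0h)_{ij}^2\Big)^{1/2}
\ge\sqrt{aq}\,\Big(\sum_j\Big(\sum_i|(A_0h)_{ij}|\Big)^2\Big)^{1/2}\ge aq\nrm h .
\]

At most $\eps n/(\eta N)\le\beta K$ slots are not good. Let $\mathcal B$ be the set of the rows assigned to them, so that $|\mathcal B|\le4\beta d$, and let $\mathcal G$ be its complement. Put $h=\widehat m-m$ and $e=\widehat y-Am$. By \eqref{eq:decode} we have $\nrm{Ah-e}_1\le\nrm e_1$. The triangle inequality, applied separately on $\mathcal B$ and on $\mathcal G$, then gives
\[
\nrm{Ah}_1\le2\nrm{(Ah)_{\mathcal B}}_1+2\nrm{e_{\mathcal G}}_1\le8\sqrt{\beta d}\,\nrm h+4\sqrt d\,\nrm{e_{\mathcal G}},
\]
where we used $\nrm{Ah}=2\nrm h$. Since $8\sqrt\beta=a/2$, inequality \eqref{eq:l1} yields $\nrm h\le(8/a)\nrm{e_{\mathcal G}}$. By \eqref{eq:slot},
\[
\nrm{\widehat m-m}^2\le C\ell^4\,\frac db\Big(\eps^2+\frac bN\Big)\le C\ell^4\Big(\frac{\eps^2d}b+\frac dn+\frac{d^2b}{wn}\Big).
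\]
The choice \eqref{eq:b} and the inequality $w\ge d$ give
\[
\frac{d^2b}{wn}\le\frac dn+\frac{\eps d^{3/2}}{\sqrt{wn}},\qquad
\frac{\eps^2d}b\le2\Big(\frac{\eps d^{3/2}}{\sqrt{wn}}+\frac{\eps^2d}{\sqrt w}+\eps^2+\frac dn\Big).
\]
As $w\ge s/(2C_1\ell^2)$, we obtain $\nrm{\widehat m-m}^2\le C\ell^5\rho^2$.

\paragraph{Step 5 --- the memory.}
When \eqref{eq:mode} holds we store, for each round begun so far, the number of accepted points and the sums of $y_t$ and of $y_ty_t^\top$ over these points. The current $\theta$ and $E$ are functions of these quantities, so they need not be stored or rounded. This makes $O(b^2\ell)$ numbers of $O(\ell)$ bits for each active group.

In the other case, a window takes $O(b^2\ell)$ bits. The approximate medians are maintained by the deterministic algorithm of Greenwald and Khanna \cite{GK}, which for a fixed relative rank accuracy stores $O(\ln(2n))$ values and counters per coordinate.

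In both cases an active group uses $O(b^2\ell^2)$ bits, and at most $w/b^2$ groups are active at a time. The vector $\widehat y$ takes $O(d\ell)$ bits. The total is $O(w\ell^2)$, which is at most $s$ when $C_1$ is large enough. \qed

\end{document}
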